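\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem*{corollary}{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\title{The Duffin-Schaeffer problem for real denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorems of Khintchine and of Koukoulopoulos and Maynard concern
approximation with integer denominators. We consider instead an arbitrary
sequence of real numbers $\lambda_n$ whose gaps are bounded below, and an
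arbitrary $\psi:\N\to[0,1/2]$. We prove that there is an absolute constant
$c$ such that $\|\lambda_nx\|<\psi(n)$ has infinitely many solutions for
almost all $x$ whenever
\[
\sum_n\frac{\psi(n)}{(\log 1/\psi(n))^{c}}=\infty .
\]
If $\lambda_n\gg n^{\alpha}$ with $\alpha>1$ then every $c>1$ will do, and
this range is best possible. We also show that Khintchine's theorem is false
for some sequences with $\lambda_n=n+o(1)$.
\\[3ex]
{\it Keywords: metric Diophantine approximation, non-integer sequences,
Dirichlet polynomials}\\
{\it Mathematics Subject Classification 2020: 11J83, 11K60, 11N36}
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ and $\ell$ are primes, $\|x\|$ is the distance from $x$ to
the nearest integer, and $|E|$ is the Lebesgue measure of $E\subseteq\R$. We
write $f\ll g$ for $f=O(g)$, and $f\asymp g$ when $f\ll g\ll f$.

A sequence $\Lambda=(\lambda_n)$ of positive real numbers is \emph{separated}
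if there is a $g>0$ with $\lambda_{n+1}-\lambda_n\ge g$ for all $n$. Given
such a sequence and a function $\psi:\N\to[0,1/2]$, put
\[
W(\Lambda,\psi):=\{x>0:\ \|\lambda_nx\|<\psi(n)
\text{ for infinitely many }n\}.
\]
By the Borel-Cantelli Lemma this set is null when $\sum\psi(n)$ converges.
Khintchine \cite{K} showed that for $\lambda_n=n$ and decreasing $\psi$ it has
full measure when the series diverges. Duffin and Schaeffer \cite{DS} showed
that divergence alone is not enough in general. This leaves the following
problem.

\begin{question}\label{q1}
How much stronger than the divergence of $\sum\psi(n)$ must a condition on
$\psi$ be, if it is to force $W(\Lambda,\psi)$ to have full measure for
separated sequences $\Lambda$?
\end{question}

For integers $\lambda_n$ a great deal is known. The Duffin-Schaeffer
Conjecture, proved first under extra divergence \cite{HPV,BHHV,ALMTZ} and then
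in full by Koukoulopoulos and Maynard \cite{KM}, shows that the divergence of
$\sum\psi(n)\varphi(\lambda_n)/\lambda_n$ suffices. Hauke-Treuer and Munsch
\cite{HM} have recently studied rates of approximation which are valid for
every integer sequence.

For real $\lambda_n$ there are no reduced fractions and no greatest common
divisors. Weyl \cite{W} proved that $(\lambda_nx)$ is uniformly distributed
modulo one for almost all $x$, and the discrepancy bounds of Cassels \cite{C2}
and of Erd\H{o}s and Koksma \cite{EK} give full measure for
$\psi(n)=n^{-1/2+\eps}$. The metric theory of non-integer sequences is
described in \cite[Chapter 6]{Harman}. We know of no earlier result which
treats every separated sequence and every $\psi$ with only a logarithmic loss.
Our main theorem does this. It is stated in terms of the series
\begin{equation}\label{series}
\sum_{n:\ \psi(n)>0}\frac{\psi(n)}{(\log 1/\psi(n))^{c}},
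\end{equation}
which does not involve $\Lambda$.

\begin{theorem}\label{general}
Let $\Lambda$ be separated and let $\psi:\N\to[0,1/2]$. If \eqref{series}
diverges for $c=130$, then $W(\Lambda,\psi)$ has full measure.
\end{theorem}

Under a mild restriction we can find the exact range of admissible exponents.

\begin{theorem}\label{sharp}
Let $\Lambda$ be separated, let $\psi:\N\to[0,1/2]$, and let $\delta>0$ and
$c>1$. If the terms of \eqref{series} with $\psi(n)\ge\lambda_n^{-1+\delta}$
have a divergent sum, then $W(\Lambda,\psi)$ has full measure. The statement
is false for $c=1$, even for sequences with $\lambda_n\ge n^2$.
\end{theorem}

If $\lambda_n\gg n^\alpha$ for some $\alpha>1$, then for small $\delta$ the
omitted terms have a convergent sum. Thus for this class of sequences the
divergence of \eqref{series} is a sufficient condition precisely when $c>1$.
We have not determined the critical exponent for the class of all separated
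sequences; it lies between $1$ and $130$.

In particular, for every separated sequence and almost all $x$ we have
\[
\|\lambda_nx\|<\frac{(\log n)^{129}}{n}\qquad\text{infinitely often},
\]
and $129$ may be replaced by any $\eps>0$ if $\lambda_n\gg n^\alpha$ with
$\alpha>1$. We also obtain, for real denominators, a dimension formula which
is familiar for integers (see \cite[Chapter 10]{Harman}).

\begin{corollary}
Let $\Lambda$ be separated and let $\psi:\N\to[0,1/2]$. The Hausdorff
dimension of $W(\Lambda,\psi)$ is $\min(1,s_0)$, where
$s_0=\inf\{s>0:\sum_n\lambda_n^{1-s}\psi(n)^s<\infty\}$.
\end{corollary}

The example which rules out $c=1$ is very irregular, and one might expect the
loss to disappear in regular situations.

\begin{question}\label{q2}
Does Khintchine's theorem remain true, for decreasing $\psi$, when
$\lambda_n=n+o(1)$?
\end{question}

It does not, and almost a whole logarithm can be lost.

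\begin{theorem}\label{example}
Let $\alpha\ge1$. There are numbers $\theta_n\in[0,1/2]$, with
$\theta_n\le\exp(-(\log\log n)^{3/2})$ for large $n$, such that
$\lambda_n=(n+\theta_n)^\alpha$ has the following property. For almost all $x$
and every $\eps>0$,
\[
\|\lambda_nx\|\ge\frac1{n(\log n)^{\eps}}\qquad\text{for all large }n.
\]
\end{theorem}

Several ideas in the proofs are borrowed. Sieve bounds for overlaps go back to
Erd\H{o}s \cite{E2} and to Pollington and Vaughan \cite{PV}. Prime numerators
are used in \cite{Harman}, and rough numbers in \cite{HM}. In
\cite{BHHV,ALMTZ} extra divergence pays for an average over rescalings of
$\psi$, which removes an Euler product from the overlap bound. In
\S\ref{secsharp} we rescale the numerators for the same purpose. The treatment
of Dirichlet polynomials in \S\ref{secgeneral} follows Matom\"aki and
Radziwi\l\l\ \cite{MR}. Theorem \ref{example} rests on the phenomenon behind
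the multiplication table problem of Erd\H{o}s \cite{E1}.

\section{The basic framework}

The set $W(\Lambda,\psi)$ is not periodic, so the usual zero-one laws do not
apply. The following substitute uses, as Cassels \cite{C1} does, only
multiplication by integers. Write $I(\eta)=[\eta,32\eta]$ and
\[
S_H=\{x>0:\ \|\lambda_nx\|<\psi(n)/H\text{ for some }n\ge H\}.
\]

\begin{lemma}\label{zeroone}
Suppose that there is a $\kappa>0$ such that $|S_H\cap I(\eta)|\ge\kappa\eta$
for all $H\in\N$ and all $\eta\in(0,1]$. Then $W(\Lambda,\psi)$ has full
measure.
\end{lemma}

\begin{proof}
The sets $S_H$ decrease to a set $S\subseteq W(\Lambda,\psi)$ with
$|S\cap I(\eta)|\ge\kappa\eta$. For $k\in\N$ we have $kS_{kH}\subseteq S_H$,
and hence $kS\subseteq S$. Let $\mu$ be the measure $dx/x$, and fix
$U=[y,y']$ with $0<y<y'\le2y$. Since $\sum_{k:\,kx\in U}1/k\to\mu(U)$ as
$x\to0$, we find as $\eta\to0$ that
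\[
\frac{\kappa}{32}\,(\mu(U)+o(1))
\le\sum_{k}\frac1k\,\mu\bigl(S\cap I(\eta)\cap k^{-1}U\bigr)
\le\mu(S\cap U)\sum_{y/(32\eta)\le k\le 2y/\eta}\frac1k .
\]
The last sum tends to $\log64$. So $\mu(S\cap U)\gg\kappa\mu(U)$ for every
such $U$, and the Lebesgue density theorem finishes the proof.
\end{proof}

We shall use the upper bound sieve in the following standard form
(see \cite{HR}).

\begin{lemma}\label{sieve}
Let $r\in\{1,2\}$ and $z\ge2$, and let $B\subset\R^r$ be a product of
intervals of length at least $z$. Let $\cP$ be a set of odd primes
$\ell\le z$, and for each of them let $C_\ell\subset(\Z/\ell\Z)^r$ have at
most $2\ell^{r-1}$ elements. The number of integer points of $B$ which lie in
no $C_\ell$ is
\[
\ll\operatorname{vol}(B)\prod_{\ell\in\cP}
\Bigl(1-\frac{\#C_\ell}{\ell^r}\Bigr),
\]
with an absolute implied constant.
\end{lemma}

The next lemma connects the spacing of points with their Fourier transform.

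\begin{lemma}\label{fejer}
Let $\sigma$ be a probability measure on $\R$ with finite support, let $T>0$,
and put $\widehat\sigma(t)=\int e^{itu}\,d\sigma(u)$ and
$Y=\int_{-T}^T|\widehat\sigma(t)|^2\,dt$. Then
\begin{itemize}
\item[(i)] $Y\le4\pi T\,(\sigma\times\sigma)\{(u,u'):|u-u'|\le1/T\}$;
\item[(ii)] the set of points within $1/T$ of the support of $\sigma$ has
measure at least $1/Y$.
\end{itemize}
\end{lemma}

\begin{proof}
The Fej\'er kernel $F(u)=\int_{-1}^1(1-|t|)e^{itu}\,dt$ is non-negative, and
is at least $1/2$ on $[-2,2]$. Hence
\[
Y\le2\int_\R F(t/T)|\widehat\sigma(t)|^2\,dt
=4\pi T\iint\max(0,1-T|u-u'|)\,d\sigma(u)\,d\sigma(u'),
\]
which gives (i). For (ii) let $f(v)=\sigma([v-1/T,v+1/T])$. Then $\int f=2/T$
and
\[
\int f^2\le\frac2T\,(\sigma\times\sigma)\{|u-u'|\le2/T\}
\le\frac4T\iint F(T(u-u'))\,d\sigma(u)\,d\sigma(u')\le\frac{4Y}{T^2}.
\]
Now apply the Cauchy-Schwarz inequality on the support of $f$.
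\end{proof}

Before going on we explain what has to be overcome. Intervals centred at
$a/\lambda_m$ and $b/\lambda_n$ meet when $(a,b)$ lies in a long thin
parallelogram. If $\lambda_m/\lambda_n$ is close to a fraction $u/v$, the
multiples of $(u,v)$ may far outnumber the area of this parallelogram. For
real $\lambda_n$ these approximate coincidences need not be consistent with
one another, and we cannot count them by means of greatest common divisors.

Prime numerators dispose of the multiples, but at two costs. The first is an
unbounded singular series in the sieve bound for pairs of primes. We remove it
by multiplying the numerators by all integers up to a small power of a
logarithm. The second appears when $\lambda_n\psi(n)$ is small. The
parallelogram is then too small to be sieved effectively, and the second
moment bound is too large by up to two logarithms. We recover them by
multiplying the numerators by one further prime, whose size is a large power
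of a logarithm.

\section{Proof of Theorem \ref{sharp}}\label{secsharp}

We first prove a finite statement.

\begin{proposition}\label{propsharp}
Let $\delta,\eps,\eta\in(0,1]$, and let $Z$ be sufficiently large in terms of
$\delta,\eps,\eta$ and $g$. Let $\cN\subset\N$ be a finite set such that
\[
Z^{-3}\le\psi(n)\le Z^{-1}\quad\text{and}\quad\lambda_n\psi(n)\ge Z^\delta
\quad\text{for }n\in\cN,\qquad
\sum_{n\in\cN}\psi(n)\ge(\log Z)^{1+\eps}.
\]
Then the set of $x\in I(\eta)$ with $\|\lambda_nx\|<\psi(n)$ for some
$n\in\cN$ has measure at least $\kappa\eta$, where $\kappa>0$ depends only on
$\delta$ and $\eps$.
\end{proposition}

\begin{proof}
Implied constants in this proof depend at most on $\delta$ and $\eps$. Note
that $\lambda_n\ge Z$ for $n\in\cN$. Put
\[
K=(\log Z)^{\eps/4},\quad z=Z^{\delta/3},\quad \rho=\frac{\log K}{\log Z},
\quad y_n=\min(Z^5,\lambda_n^{2/3}),\quad r_n=\frac{\psi(n)}{\lambda_n}.
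\]
Let $\cA_n$ be the set of integers in $(2\eta\lambda_n,4\eta\lambda_n]$ of the
form $kq$, where $1\le k\le K$ and $q$ has no prime factor up to $y_n$. This
representation is unique, and no element of $\cA_n$ has a prime factor in
$(K,z]$. For large $y$ and $X\ge y$, the number of integers in $(X,2X]$ with
no prime factor up to $y$ is $\asymp X/\log y$ (see \cite[Chapter III.6]{T}).
Since $\log y_n\asymp\log Z$, summing over $k$ gives
$\#\cA_n\asymp\eta\rho\lambda_n$. The set
\[
\cE_n=\bigcup_{a\in\cA_n}\Bigl(\frac a{\lambda_n}-r_n,\
\frac a{\lambda_n}+r_n\Bigr)
\]
therefore has measure $\asymp\eta\rho\psi(n)$. It lies in $I(\eta)$, and its
points satisfy $\|\lambda_nx\|<\psi(n)$.

Call $m,n\in\cN$ \emph{linked} if $|u\lambda_n-v\lambda_m|\le K/\eta$ for some
integers $1\le u,v\le K$. We claim that
\begin{equation}\label{overlap}
|\cE_m\cap\cE_n|\ll\eta^{-1}|\cE_m|\,|\cE_n|
\qquad\text{if $m$ and $n$ are not linked.}
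\end{equation}
Let $R=\max(r_m,r_n)\le Z^{-2}$ and $V=\eta R\lambda_m\lambda_n$, and consider
the parallelogram
\[
\cC=\Bigl\{(a,b)\in\R^2:\ |a|\le4\eta\lambda_m,\
\Bigl|\frac a{\lambda_m}-\frac b{\lambda_n}\Bigr|\le2R\Bigr\}.
\]
Its area is $32V$, and $V\ge\eta Z^\delta$ because $R\ge\sqrt{r_mr_n}$. If
$\Sigma$ is the number of points of $\cA_m\times\cA_n$ in $\cC$, then
$|\cE_m\cap\cE_n|\le2\min(r_m,r_n)\Sigma$. So \eqref{overlap} will follow from
\begin{equation}\label{count}
\Sigma\ll V\rho^2 .
\end{equation}

Let $\nu$ be the norm with unit ball $\cC$. Let $e=(u,v)$ be a non-zero
integer vector of least norm, and put $T=1/\nu(e)$. By Minkowski's theorem
$T^2\ge8V$, so $T\ge z$. For any $(a,b)\in\cC$ the parallelogram with vertices
$\pm Te$ and $\pm(a,b)$ lies in $\cC$. Comparing areas,
\begin{equation}\label{jbound}
|ub-va|\le J:=16V/T\qquad\text{for all }(a,b)\in\cC .
\end{equation}
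Choose an integer vector $f$ of least norm subject to $\det(e,f)=1$, and let
$d=\min_{s\in\R}\nu(f+se)$. Then $\nu(f)\le d+\nu(e)/2\le d+\nu(f)/2$, so
$\nu(f)\le2d$. Write an integer point of $\cC$ as $(a,b)=te+jf$, so that
$j=ub-va$. We have $|j|d\le1$, whence $\nu(jf)\le2$ and $\nu(te)\le3$. Thus
\[
|t|\le3T,\qquad |j|\le J .
\]

Suppose first that $J\ge z$. For each prime $\ell\in(K,z]$, the condition
$\ell\nmid ab$ excludes $2\ell-1$ classes of $(t,j)$ modulo $\ell$. Lemma
\ref{sieve} and Mertens' theorem give $\Sigma\ll TJ\rho^2$, which is
\eqref{count}.

Suppose now that $J<z$. Applying \eqref{jbound} to the points
$(0,2R\lambda_n)$ and $(2R\lambda_m,0)$ gives $|u|,|v|\le zZ^3\le Z^4$. If
$uv=0$ then $|j|$ is equal to $a$ or $b$. For points of $\cA_m\times\cA_n$
both exceed $2\eta Z>J$, so $\Sigma=0$. We may therefore assume that $uv\ne0$.

Fix $j\ne0$. For $\ell\nmid uvj$ the conditions $\ell\mid a$ and $\ell\mid b$
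define two distinct classes of $t$ modulo $\ell$. Since $|uvj|\le Z^9$, the
integer $uvj$ has $O(\log Z)$ prime factors, and so
\[
\sum_{\ell\mid uvj,\ \ell>K}\frac1\ell
\le\sum_{K<\ell\le\log Z}\frac1\ell+O(1)\ll1 .
\]
By Lemma \ref{sieve} this value of $j$ contributes $\ll T\rho^2$ to $\Sigma$.
There are at most $2J$ non-zero values of $j$, so together they contribute
$\ll V\rho^2$.

There remain the points $(a,b)=t(u,v)$ of $\cA_m\times\cA_n$, where we may
take $t,u,v>0$. If there is such a point with $u,v\le K$, then
$t\ge2\eta\max(\lambda_m,\lambda_n)/K$ and
\[
|u\lambda_n-v\lambda_m|\le\frac{2R\lambda_m\lambda_n}t
\le\frac K\eta\,R\min(\lambda_m,\lambda_n)\le\frac K\eta ,
\]
so $m$ and $n$ are linked. Hence one of $u,v$ exceeds $K$, say $u$. As $u$
divides $a=kq$, it is divisible by a prime factor of $q$, and so
$y_m<u\le Z^4$. This forces $y_m=\lambda_m^{2/3}$. Then $q<y_m^2$ is prime and
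divides $u$, and $t=a/u\le K$. So there are at most $K\ll V\rho^2$ such
points. This proves \eqref{count} and \eqref{overlap}.

Each $n$ is linked to at most $D=K^2(1+2K/(\eta g))$ indices, itself included.
Also $S=\sum_{n\in\cN}|\cE_n|\gg\eta K^4$, so $D\le S/\eta$ for large $Z$.
Consequently
\[
\sum_{m,n\in\cN}|\cE_m\cap\cE_n|\ll\eta^{-1}S^2+DS\ll\eta^{-1}S^2,
\]
and the Cauchy-Schwarz inequality gives $|\bigcup_{n\in\cN}\cE_n|\gg\eta$.
\end{proof}

We can now prove Theorem \ref{sharp}. We may assume that $\delta<1$ and that
$c=1+\eps$ with $\eps\le1$. If $\psi$ is bounded away from zero along a
subsequence, Weyl's theorem for that subsequence gives the result. So assume
that $\psi(n)\to0$. For $h\in\N$ let $Z_h=\exp(2^h)$ and
\[
\cN_h=\{n:\ Z_h^{-2}<\psi(n)\le Z_h^{-1},\
\psi(n)\ge\lambda_n^{-1+\delta}\}.
\]
These sets are finite, and our hypothesis implies that
\[
\sum_{n\in\cN_h}\psi(n)\ge h^{-2}(\log Z_h)^{1+\eps}
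\]
for infinitely many $h$. For $n\in\cN_h$ we have $\lambda_n\ge Z_h$, and hence
$\lambda_n\psi(n)\ge Z_h^\delta$. Given $H$ and $\eta$, choose such an $h\ge H$
so large that $\min\cN_h\ge H$ and that Proposition \ref{propsharp} applies to
$\cN_h$ with $\psi/h$, $\delta/2$, $\eps/2$ in place of $\psi,\delta,\eps$. We
obtain $|S_H\cap I(\eta)|\ge\kappa\eta$ with $\kappa$ independent of $H$ and
$\eta$, and Lemma \ref{zeroone} gives full measure.

For $c=1$ we use a form of the example of Duffin and Schaeffer \cite{DS}. For
each $i\ge1$ choose $B_i\in\N$ with
\[
\sum_{b\le B_i}\frac1{2^ib\log(2^ib)}\ge1 .
\]
Let $\Lambda$ consist of the numbers $\gamma_i/b$ with $i\ge1$ and
$1\le b\le B_i$, and give $\psi$ the value $1/(2^ib)$ at the corresponding
index. If the $\gamma_i$ are multiples of $B_i!$ which increase fast enough,
then these numbers are distinct integers, $\lambda_n\ge n^2$ and
$\psi(n)\ge\lambda_n^{-1/2}$. The series \eqref{series} diverges for $c=1$.
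However $\|\gamma_ix/b\|<1/(2^ib)$ implies $\|\gamma_ix\|<2^{-i}$, so
$W(\Lambda,\psi)$ is null by the Borel-Cantelli Lemma. \qed

\section{Proof of Theorem \ref{general}}\label{secgeneral}

Small values of $\lambda_n\psi(n)$ require an inequality of Hal\'asz type for
primes, with no loss of logarithms. It is in the spirit of
\cite[Lemma 11]{MR}, and we prove the version we need. For $P\ge2$ let
$A_P(t)$ denote the average of $p^{it}$ over the primes $P<p\le2P$.

\begin{lemma}\label{halasz}
Let $P$ be large, and let $\cT\subseteq[-P^{2.01},P^{2.01}]$ be measurable
with $|\cT|\le P^{1/10}$. Then $\int_\cT|A_P(t)|^2\,dt\ll1$.
\end{lemma}

\begin{proof}
Fix a smooth $w\ge0$, supported in $[1/2,3]$, with $w\ge1$ on $[1,2]$. By the
fundamental lemma of the sieve \cite[Lemma 6.3]{IK} there are real numbers
$\xi_d$, supported on $d\le P^{1/10}$, with $\xi_1=1$ and $|\xi_d|\le1$, such
that $\sum_{d\mid n}\xi_d\ge0$ for all $n$ and
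$0\le\sum_d\xi_d/d\ll1/\log P$. Put
\[
G(t)=\sum_nw(n/P)\,n^{it}\sum_{d\mid n}\xi_d
=\sum_d\xi_d\sum_mw(dm/P)(dm)^{it}.
\]
For $|t|\le P^{1/2}$ we compare the last inner sum with an integral. It equals
\[
\frac{P^{1+it}}d\int w(u)u^{it}\,du+O(1+|t|),
\]
and the integral here is $\ll(1+t^2)^{-1}$. For $P^{1/2}<|t|\le2P^{2.01}$ we
use van der Corput's exponent pair $(1/6,2/3)$ (see \cite{GK}) and partial
summation. They bound the inner sum by
$O((P/d)^{1/2}|t|^{1/6}+P/(d|t|))$, and the sum of this over $d$ is
$\ll P^{0.89}$. Altogether
\[
G(t)\ll\frac P{\log P}\Bigl(\frac1{1+t^2}+P^{-1/10}\Bigr)
\qquad(|t|\le2P^{2.01}).
\]
The quantity $X=\int_\cT|A_P|^2$ is the average over $P<p\le2P$ of
$\int_\cT\overline{A_P(t)}p^{it}\,dt$. The coefficients of $G$ are
non-negative, and are at least $1$ at these primes. By the Cauchy-Schwarz
inequality,
\[
X^2\ll\frac{\log P}P\int_\cT\int_\cT
\overline{A_P(t)}A_P(t')G(t-t')\,dt\,dt'
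\le\frac{X\log P}P\,\sup_{t\in\cT}\int_\cT|G(t-t')|\,dt'\ll X .\qedhere
\]
\end{proof}

\begin{proposition}\label{propgeneral}
Let $\eta\in(0,1]$, and let $N$ be sufficiently large in terms of $\eta$ and
$g$. Let $\cL$ be a set of $M$ terms of $\Lambda$ lying in $[N,2N)$, and
suppose that
\[
0<\beta\le N^{-1/2},\qquad M\beta\ge(\log N)^{123}.
\]
Then the set of $x\in I(\eta)$ with $\|\lambda x\|<\beta$ for some
$\lambda\in\cL$ has measure at least $\kappa\eta$, where $\kappa>0$ is an
absolute constant.
\end{proposition}

\begin{proof}
Implied constants in this proof are absolute. Put
\[
K=(\log N)^{61},\qquad P=\frac{4\eta N}K,\qquad T=\frac{64\eta N}\beta,
\qquad D(t)=\frac1M\sum_{\lambda\in\cL}\lambda^{-it}.
\]
Since $M\le1+N/g$, for large $N$ we have
\begin{equation}\label{sizes}
1\le T\le N^2\le P^{2.01},\qquad
\frac T{P^2}=\frac{4K^2}{\eta N\beta}\le1,\qquad
\frac T{MP}=\frac{16K}{M\beta}\le1 .
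\end{equation}
Consider the points $\ell p/\lambda$ with $K<\ell\le2K$, $P<p\le2P$ and
$\lambda\in\cL$. They lie in $[2\eta,16\eta]$. If $\log x$ is within $1/T$ of
$\log(\ell p/\lambda)$, then $x\in I(\eta)$ and
$|\lambda x-\ell p|\le2\ell p/T<\beta$. By Lemma \ref{fejer}(ii) it is
therefore enough to prove that
\begin{equation}\label{goal}
\int_{-T}^T|A_K(t)A_P(t)D(t)|^2\,dt\ll1 .
\end{equation}

We begin by leaving out the factor $A_K$. By Lemma \ref{fejer}(i) we must
count the solutions of
\[
|\log(p/p')-\log(\lambda/\lambda')|\le1/T,
\qquad P<p,p'\le2P,\quad\lambda,\lambda'\in\cL .
\]
If $p=p'$ then $|\lambda-\lambda'|\le2N/T<g$, so $\lambda=\lambda'$. This gives
$\ll MP/\log N$ solutions. The fractions $p/p'$ with $p\ne p'$ are distinct,
and their logarithms are at least $1/(4P^2)$ apart. So each pair
$\lambda,\lambda'$ gives at most $1+8P^2/T$ further solutions. Using
\eqref{sizes},
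\begin{equation}\label{mean}
\int_{-T}^T|A_P(t)D(t)|^2\,dt
\ll\frac{T\log N}{MP}+(\log N)^2\Bigl(\frac T{P^2}+1\Bigr)\ll(\log N)^2 .
\end{equation}

Next we bound the measure of
\[
\cT=\{t\in[-T,T]:\ |A_K(t)|\ge1/\log N\}.
\]
Let $s=\lceil2\log N/\log K\rceil$, so that $K^s\ge T$ and $s\log K\le3\log N$.
We can write $A_K(t)^s=\sum_{n\le(2K)^s}c_nn^{it}$, where $\sum_nc_n=1$ and
$0\le c_n\le s!\,(2K^{-1}\log K)^s$. The mean value theorem for Dirichlet
polynomials \cite[Theorem 9.1]{IK} gives
\[
\int_{-T}^T|A_K(t)|^{2s}\,dt\ll(T+(2K)^s)\sum_nc_n^2
\ll(4s\log K)^s\le(12\log N)^s .
\]
Hence $|\cT|\ll(12(\log N)^3)^s=N^{6/61+o(1)}$, and so $|\cT|\le P^{1/10}$ for
large $N$.

Since $|A_K|\le1$ and $|D|\le1$, the integral in \eqref{goal} is at most
\[
\frac1{(\log N)^2}\int_{-T}^T|A_P(t)D(t)|^2\,dt+\int_\cT|A_P(t)|^2\,dt .
\]
Both terms are bounded, by \eqref{mean} and Lemma \ref{halasz}.
\end{proof}

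To deduce Theorem \ref{general}, suppose that \eqref{series} diverges for
$c=130$. The terms with $\psi(n)\le\lambda_n^{-2}$ have a convergent sum. By
Theorem \ref{sharp} we may assume the same of the terms with
$\psi(n)\ge\lambda_n^{-1/2}$. For the remaining $n$ we have
$\log1/\psi(n)\asymp\log\lambda_n$. So for infinitely many $h$, the sum of
$\psi(n)$ over the remaining $n$ with $2^h\le\lambda_n<2^{h+1}$ is at least
$h^{128}$. These values of $\psi$ fall into $O(h)$ dyadic ranges. Hence there
is a $\beta_0\le2^{-h/2}$, and there are $M$ of these indices with
$\psi(n)\ge\beta_0$, where $M\beta_0\gg h^{127}$.

Given $H$ and $\eta$, take such an $h$ sufficiently large and apply Proposition
\ref{propgeneral} with $N=2^h$ and $\beta=\beta_0/h$. This gives
$|S_H\cap I(\eta)|\ge\kappa\eta$, and Lemma \ref{zeroone} completes the
proof. \qed

\begin{proof}[Proof of the Corollary]
The upper bound follows by covering $W(\Lambda,\psi)$ with the intervals of
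radius $\psi(n)/\lambda_n$ about the points $a/\lambda_n$. For the lower bound
let $0<s<s'<\min(1,s_0)$, and put $\psi_s(n)=\lambda_n(\psi(n)/\lambda_n)^s$.
Since $\psi_{s'}(n)\le\psi_s(n)\lambda_n^{s-s'}$, the series
$\sum\psi_s(n)\lambda_n^{s-s'}$ diverges. It still diverges when restricted to
those $n$ with $\psi_s(n)\ge\lambda_n^{-2}$.

It follows that almost all $x$ satisfy $\|\lambda_nx\|<\psi_s(n)$ infinitely
often. This is trivial if $\psi_s(n)>1/2$ infinitely often, and otherwise
Theorem \ref{general} applies. The Mass Transference Principle \cite{BV} states
that if intervals of radii $r_i\to0$ have a limsup set of full measure in some
interval once the radii are increased to $r_i^s$, then their own limsup set has
dimension at least $s$. Applied to the intervals with $0\le a/\lambda_n\le3$,
it gives $\dim W(\Lambda,\psi)\ge s$.
\end{proof}

\section{Proof of Theorem \ref{example}}

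We choose the $\theta_n$ in one block $N\le n<2N$ at a time, where $N=2^h$ is
large, and we put $\theta_n=0$ for the finitely many remaining $n$. Our aim is
to make the fractions $a/\lambda_n$ take few distinct values. Implied constants
may depend on $\alpha$. Let $L=\log\log N$ and
\[
\theta=\exp(-2L^{3/2}),\qquad\tau=\exp(L^{9/10}),\qquad
j=\lceil L^{9/10}\rceil,\qquad y=N^{1/(4\tau)}.
\]
Let $\cP$ be the set of primes in $(\tau^2,y]$. Write $\Omega(m)$ for the
number of prime factors of $m$ in $\cP$, counted with multiplicity, and put
$\Pi=\prod_{p\in\cP}(1+\tau/p)$.

We need two counting estimates. Let $d$ run over the integers composed of
primes in $\cP$. Since $\tau^{\Omega(m)}\le\sum_{d\mid m}\tau^{\Omega(d)}$ and
$\sum_{p\in\cP}\tau^2/p^2\ll1$, we have for all $X\ge1$ and $r\ge0$
\begin{equation}\label{many}
\#\{1\le m\le X:\ \Omega(m)\ge r\}
\le\tau^{-r}X\prod_{p\in\cP}\Bigl(1-\frac\tau p\Bigr)^{-1}\ll\tau^{-r}X\Pi .
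\end{equation}
An integer $a$ with $\Omega(a)<j$ has the form $da'$, where $\Omega(d)<j$ and
$a'$ has no prime factor in $\cP$. Here $d\le y^j\le N^{1/2}$. So for $X\ge N$,
Lemma \ref{sieve} gives
\begin{equation}\label{few}
\#\{1\le a\le X:\ \Omega(a)<j\}
\ll X\,\frac{\log\tau}{\log y}\Bigl(1+\sum_{p\in\cP}\frac1p\Bigr)^j
=X(\log N)^{-1+o(1)} .
\end{equation}

Now form a random squarefree integer $b$ by including each $p\in\cP$
independently with probability $\tau/(p+\tau)$. Each possible value $b$ has
probability $\tau^{\Omega(b)}/(b\Pi)$. The expectation of $\log b$ is at most
$2\tau\log y=\frac12\log N$, so $b<N$ with probability at least $1/2$. Sort
these $b$ according to their dyadic range and the value of $\Omega(b)$; there
are at most $h^2$ classes. We find an integer $k$, a power of two $U\le N/2$,
and a set $B$ of integers in $[U,2U)$ such that
\begin{equation}\label{Bsize}
\Omega(b)=k\quad(b\in B),\qquad\#B\ge\frac{U\Pi}{2h^2\tau^k}.
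\end{equation}

We shall take the $\lambda_n$ from a few sets of the form
$\{\gamma/b:b\in B\}$. Let $\gamma$ be uniformly distributed in
$[0,2U(2N)^\alpha]$, and let $N\le n<2N$. The intervals
$[bn^\alpha,b(n+\theta)^\alpha]$ with $b\in B$ lie in this range. They are
disjoint, because $b((1+\theta/n)^\alpha-1)\ll\theta$, and each has length at
least $U\theta N^{\alpha-1}$. So with probability $\gg\theta\,\#B/N$, some
$\gamma/b$ lies in $[n^\alpha,(n+\theta)^\alpha]$.

Take $t$ independent copies $\gamma_1,\dots,\gamma_t$ of $\gamma$. By the union
bound over $n$, for a suitable
\begin{equation}\label{tsize}
t\ll\frac{N\log N}{\theta\,\#B}
\end{equation}
there is an outcome in which every one of the intervals
$[n^\alpha,(n+\theta)^\alpha]$ contains some $\gamma_i/b$. Define $\lambda_n$ to
be such a number. Then $\lambda_n=(n+\theta_n)^\alpha$, with
$0\le\theta_n\le\theta\le\exp(-(\log\log n)^{3/2})$.

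Fix $R\ge1$ and put $X=R(2N)^\alpha+1$. We count the distinct values of
$a/\lambda_n$ with $0\le a\le X$ and $N\le n<2N$. By \eqref{few}, those with
$a=0$ or $\Omega(a)<j$ number at most $NX(\log N)^{-1+o(1)}$. Each of the others
has the form $m/\gamma_i$, where $m=ab\le2UX$ and $\Omega(m)\ge k+j$. By
\eqref{many}, \eqref{Bsize} and \eqref{tsize} their number is
\[
\ll t\,\tau^{-k-j}UX\Pi\ll\frac{NX(\log N)^3}{\theta\tau^j}\ll\frac{NX}{\log N},
\]
since $\tau^j\ge\exp(L^{9/5})$.

Finally, fix $\eps>0$. Suppose that $0<x\le R$ and that
$\|\lambda_nx\|<n^{-1}(\log n)^{-\eps}$ for some $n$ in the block. Then $x$ is
within $N^{-1-\alpha}(\log N)^{-\eps}$ of one of the values just counted. The
set of such $x$ therefore has measure at most $R\,h^{-1-\eps+o(1)}$, which is
summable over $h$. The theorem follows from the Borel-Cantelli Lemma, on
letting $R$ and $1/\eps$ run through the positive integers. \qed

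\end{document}
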